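# Streaming High Dimensional EMD to Any Constant Factor Takes Near-Linear Space

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the space needed to approximate the Earth Mover's Distance (EMD) between two multisets of $n$ high-dimensional points within a constant factor. For every constant factor and every constant number of passes, a streaming algorithm needs $n^{1-o(1)}$ bits, so storing the input is essentially optimal. This holds for insertion-only streams in dimension $\lceil\log_2 n\rceil$, under every $\ell_p$ norm with $1\le p<\infty$. The previous lower bound for a $c$-approximation was $\Omega(\log n/c)$ bits. The result separates EMD from the minimum spanning tree, whose cost has constant-factor approximations in $n^{\epsilon}$ space.

We also show that additional space does improve on the $\tilde O(\log n)$ approximation of Chen, Jayaram, Levi and Waingarten. On hypercubes of polylogarithmic dimension, two passes and $n^{o(1)}$ space suffice for a factor of $\tilde O(\sqrt{\log n})$.

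## 1 Introduction

For multisets $A,B\subset\mathbb R^d$ of size $n$, the Earth Mover's Distance is
$$\mathsf{EMD}_p(A,B)=\min_{M}\sum_{(a,b)\in M}\|a-b\|_p ,$$
where $M$ ranges over perfect matchings between $A$ and $B$. In Indyk's geometric streaming model [Ind04], the points arrive one at a time, and in the turnstile version they may also be deleted. A *$c$-approximation* is an output that lies in $[\mathsf{EMD}_p,\,c\cdot\mathsf{EMD}_p]$ with probability at least $2/3$. We ask how small $c$ can be when the algorithm has much less memory than the input occupies.

**Prior Work on Sketching and Streaming EMD.** Andoni, Indyk and Krauthgamer [AIK08] obtained a factor of $O(\log n\log(d\Delta))$ on $[\Delta]^d$. Chen, Jayaram, Levi and Waingarten [CJLW22] reached $\tilde O(\log n)$ in polylogarithmic space, using two passes for EMD and one pass for the minimum spanning tree (MST).

For several related problems, $n^\epsilon$ space brings the factor down to a constant. This is true of planar EMD on polynomial-size grids [ABIW09], high-dimensional facility location [CFJKVY22], and high-dimensional MST [CCJLW23]. For MST, a constant number of passes even gives a factor arbitrarily close to $1$.

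No such algorithm was known for high-dimensional EMD, and the lower bounds were far from excluding one. Building on [KN06], the paper [AIK08] showed that a $c$-approximation needs $\Omega(\log n/c)$ bits. Padaki, Singal and Waingarten [PSW26] recently proved an $n^{\tilde\Omega(1/c^2)}$ turnstile lower bound for Euclidean diameter, and they point out the remaining gap for EMD.

### 1.1 Our Results

Our main theorem shows that the exponent of the space does not decrease at all as the constant $c$ grows.

**Theorem 1 (EMD Lower Bound).** *Fix $c\ge1$, $\epsilon>0$, $p\in[1,\infty)$ and $r\in\mathbb N$, and let $n$ be sufficiently large. Suppose Alice holds $A$ and Bob holds $B$, two multisets of size $n$ in $\{0,1\}^{\lceil\log_2n\rceil}$. Every $r$-round public-coin protocol that $c$-approximates $\mathsf{EMD}_p(A,B)$ communicates at least $n^{1-\epsilon}$ bits.*

*Consequently, every streaming algorithm with a constant approximation factor and a constant number of passes uses $n^{1-o(1)}$ bits, even on insertion-only streams.*

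The consequence follows by running the algorithm on $A$ followed by $B$. The exponent is optimal, since the input has $O(n\log n)$ bits.

Repeated points are not essential. Replace the $j$-th copy of $x$ by $\lceil\log_2n\rceil$ repetitions of $x$, followed by $j-1$ in binary. This produces sets in dimension $O(\log^2n)$ and preserves EMD up to scaling and a factor of $2$.

The proof of Theorem 1 connects streaming to local graph algorithms. The same connection gives an upper bound.

**Theorem 2 (EMD Two-Pass Algorithm).** *Let $d\ge2$, and let $R$ be an integer with $2\le R\le\log_2n$. There is a two-pass algorithm for turnstile streams of length $\mathrm{poly}(n)$ that approximates $\mathsf{EMD}_1$ on $\{0,1\}^d$ within*
$$O\!\left(\frac{\log n}{R}\cdot\log^2d\cdot\log^3R\right)$$
*using $\exp\big(O(R^2(\log\log nd)^4)\big)+d\cdot\mathrm{polylog}(nd)$ bits.*

For $d=\mathrm{polylog}(n)$, taking $R\approx\sqrt{\log n}/(\log\log n)^3$ gives a $\tilde O(\sqrt{\log n})$-approximation in $n^{o(1)}$ space. This range of dimensions includes the hard instances of both [AIK08] and Theorem 1.

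In dimension $\lceil\log_2 n\rceil$, the best two-pass factor in $n^{1-\epsilon}$ space therefore lies between $\omega(1)$ and $\tilde O(\sqrt{\log n})$. We do not determine its growth rate. The proof of Theorem 1 uses compactness and gives no explicit rate.

### 1.2 Technical Overview

**The Main Idea: Protocols Only Count Visible Patterns.** In our instances, $A-B$ is a sum of many constant-size signed configurations, each placed randomly in the cube, plus a little noise. Informally, a protocol with $n^{1-\epsilon}$ bits can inspect an $n^{-\Omega(\epsilon)}$ fraction of the cube in each round. It will therefore not find, in a single round, many points of one configuration whose locations are nearly independent given what it already knows. We call a pattern *visible* if it can be discovered without such a step. The proof has two parts.

**Step 1: From Protocols to Visible Patterns.** We show that only visible patterns affect the acceptance probability. Because of the noise, the probability of each message is a smooth function of the speaker's input: its high-order differences at random locations are tiny. Smoothness survives products and quotients, which lets us handle any constant number of rounds.

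The smoothness estimate is a level-$\ell$ inequality in the spirit of [KKL88]. High-order cancellation has yielded $n^{1-\epsilon}$ bounds for graph streams [VY11], and our hybrid argument over gadgets resembles that of [AN21].

**Step 2: Visible Patterns Do Not Determine EMD.** By duality, it suffices to show that no weighted count of visible patterns approximates transportation cost. A duplication argument shows that such a count gives weight zero to patterns with two nearly orthogonal parts. On subsets of a suitably embedded hypercube, the count is then a sum of bounded-radius terms.

We refute such local formulas with a signed version of the degree-padding construction of Kapralov, Mitrović, Norouzi-Fard and Tardos [KMNT20], a relative of the graphs of Kuhn, Moscibroda and Wattenhofer [KMW16]. The homology covers of [AGŠ12, Ost12] put these graphs in a hypercube without changing their local structure.

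**The Algorithm.** Local formulas do exist at a larger radius. We approximate EMD truncated at distance $R$ by a formula of radius $\tilde O(R^2)$, using a damped scaling iteration similar to unbalanced Sinkhorn scaling [CPSV18]. We repeat it on the residual demand, as in [She17], and evaluate it at sampled points, as in [PR07].

## 2 Preliminaries

We identify multisets with their multiplicity vectors. By Kantorovich duality, EMD is the maximum of $\langle f,A-B\rangle$ over $1$-Lipschitz functions $f$.

In Sections 2–5 we fix $p$, $r$ and $\epsilon\in(0,1)$. We write $\Omega=\{0,1\}^d$ and $N=2^d$, and let $e_x\in\mathbb Z^\Omega$ be the basis vector of $x\in\Omega$. Asymptotics are as $N\to\infty$. Set
$$L=\lceil12/\epsilon\rceil,\qquad\kappa=2^{-L}/L,\qquad\eta=\frac{\epsilon}{8(r+1)}.$$

**Configurations.** A *configuration* $G$ is a finite set of unit vectors in a Euclidean space, each with a sign $\sigma_u\in\{\pm1\}$. Two configurations have the same *type* if some bijection between them preserves signs and inner products.

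The *charge* of $G$ is $\mathrm{ch}(G)=\sum_u\sigma_u$. Its *cost* is the minimum, over partial matchings $M$ of positive to negative points, of
$$\sum_{uv\in M}\big(\angle(u,v)/\pi\big)^{1/p}+\#\{\text{unmatched points}\}.$$
Thus $|\mathrm{ch}(G)|\le\mathrm{cost}(G)\le|G|$. For a function $P$ on types, define
$$\hat P(S)=\sum_{U\subseteq S}(-1)^{|S\setminus U|}P(U),\qquad\text{so that}\qquad P(G)=\sum_{S\subseteq G}\hat P(S).$$

**Placements.** We place $G$ in the cube by hyperplane rounding [Cha02]. Draw independent standard Gaussian vectors $g_1,\dots,g_d$ and set
$$\omega(u)=\big(\mathbf 1[\langle g_i,u\rangle>0]\big)_{i\le d},\qquad b_G=\sum_{u\in G}\sigma_ue_{\omega(u)} .$$
Each $\omega(u)$ is uniform in $\Omega$. The points $\omega(u)$ and $\omega(v)$ differ in each coordinate with probability $\angle(u,v)/\pi$. The law of $b_G$ depends only on the type of $G$.

**Definition 2.1.** A set $T$ of unit vectors is *free over* a set $U$ if every $u\in T$ has projection of norm at most $\kappa$ onto the span of $U\cup(T\setminus\{u\})$.

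A configuration $S$ is *hidden* if, for every ordered partition $S=S_1\sqcup\dots\sqcup S_r$ (empty parts allowed), some $S_j$ contains an $L$-element set that is free over $S_{<j}=\bigcup_{i<j}S_i$. Otherwise $S$ is *visible*.

## 3 Lower Bound for Streaming EMD

Let $\mathrm{Geo}(\rho)$ be the distribution on $\mathbb Z$ with mass proportional to $\rho^{|t|}$ at $t$. Let $z,\xi,\xi'\in\mathbb Z^\Omega$ have mutually independent entries, with
$$z_x\sim\mathrm{Geo}\big(e^{-1/N^\epsilon}\big),\qquad\xi_x,\xi'_x\sim\mathrm{Geo}\big(N^{-\eta}\big).$$

Consider a deterministic protocol in which each player holds a vector in $\mathbb Z^\Omega$. The players alternately send $r$ messages of $s\le N^{1-\epsilon}$ bits each, starting with Alice, and the transcript determines whether they accept. Now replace each message, as it is sent, by a uniformly random string with probability $1/(100r)$. We call the result a *standard protocol*. We write $F(b)$ for its probability of accepting the inputs $(z+b+\xi,\ z+\xi')$.

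The following two lemmas carry out Steps 1 and 2. They are proved in Sections 4 and 5.

**Lemma 3.1.** *Fix a standard protocol and $b\in\mathbb Z^\Omega$, and let $\Phi(G)=\mathbf E\,F(b+b_G)$. Every hidden $S$ satisfies $|\hat\Phi(S)|=O\big((2r)^{|S|}/N\big)$, with a constant depending only on $r$ and $\epsilon$.*

**Lemma 3.2.** *For every $C\ge1$ there are finitely supported distributions $\mathcal Y,\mathcal N$ on configurations such that:*

1. *for each visible type, the expected number of subsets of that type is the same under $\mathcal Y$ and $\mathcal N$;*
2. *$\mathbf E_{\mathcal N}|\mathrm{ch}(G)|>C\cdot\mathbf E_{\mathcal Y}\,\mathrm{cost}(G)$.*

**Proof of Theorem 1 assuming Lemmas 3.1 and 3.2.** Rescale the $\ell_p$ metric on $\Omega$ to $\mathrm{dist}(x,y)=(\|x-y\|_1/d)^{1/p}\le1$. By the entropy bound for Hamming balls, there is $\gamma=\gamma(\eta,p)\in(0,1)$ such that balls of radius $\gamma$ have at most $N^{\eta/4}$ points. Apply Lemma 3.2 with $C=2c/\gamma$. The resulting distributions do not depend on $N$.

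*The instances.* Let $m=\lceil N^{1-\eta/2}\rceil$. Draw $G_1,\dots,G_m$ independently, either all from $\mathcal Y$ or all from $\mathcal N$. Place them independently and let $b=\sum_ib_{G_i}$. Alice receives $z+b+\xi$ and Bob receives $z+\xi'$.

Let $K=\lceil N^{2\epsilon}\rceil$ and $n\ge2KN$. A player holding $v$ with $\|v\|_\infty\le K$ takes $K+v_x$ copies of each $x\in\Omega$, and adds copies of the origin until there are $n$ points. A player with $\|v\|_\infty>K$ takes $n$ copies of the origin. The latter case has probability $o(1)$, by geometric tail bounds for $z,\xi,\xi'$ and a Chernoff bound for $b$. Call the two multisets $A$ and $B$.

*The gap.* We have $\mathbf E\|\xi-\xi'\|_1=O(N^{1-\eta})=o(m)$. A $1$-Lipschitz $f$ vanishing at the origin satisfies $|f|\le1$. Maximizing over such $f$, we get, with probability $1-o(1)$,
$$\mathsf{EMD}(A,B)=\max_f\,\langle f,b\rangle\pm o(m).$$

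Under $\mathcal Y$, bound $\langle f,b_{G_i}\rangle$ by the placed length of an optimal matching of $G_i$ plus its number of unmatched points. These bounds are independent and bounded, and by Jensen's inequality their mean is at most $\mathbf E_{\mathcal Y}\mathrm{cost}(G)$. So, with probability $1-o(1)$,
$$\mathsf{EMD}(A,B)\le m\,\mathbf E_{\mathcal Y}\mathrm{cost}(G)+o(m).$$

Under $\mathcal N$, call $i$ *isolated* if $\omega(G_i)$ is at distance more than $\gamma$ from the origin and from every other $\omega(G_j)$. Each $i$ fails to be isolated with probability $O(mN^{\eta/4-1})=o(1)$. Let
$$f(x)=\sum_{i\text{ isolated}}\mathrm{sign}(\mathrm{ch}(G_i))\cdot\max\{0,\ \gamma/2-\mathrm{dist}(x,\omega(G_i))\}.$$
The sets in this sum are more than $\gamma$ apart, so $f$ is $1$-Lipschitz. It vanishes at the origin and on all non-isolated configurations. So, with probability $1-o(1)$,
$$\mathsf{EMD}(A,B)\ge\tfrac\gamma2\,m\,\mathbf E_{\mathcal N}|\mathrm{ch}(G)|-o(m).$$
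By the choice of $C$, a $c$-approximation distinguishes the two cases with advantage $1/3-o(1)$.

*Indistinguishability.* Fix a standard protocol, and change the laws of $G_1,\dots,G_m$ from $\mathcal Y$ to $\mathcal N$ one at a time. In each step, condition on the other configurations and their placements, and expand $\Phi(G)=\sum_{S\subseteq G}\hat\Phi(S)$. The visible terms have the same total expectation under both laws, by Lemma 3.2. The hidden terms total $O(1/N)$, by Lemma 3.1. The protocol's advantage is therefore $O(m/N)=o(1)$.

Now take a randomized protocol as in the theorem. By increasing $r$ by two at the outset, we may assume that Alice starts and that the decision is announced. Fix its coins so as to preserve its advantage. If its messages could be padded to a common length $s\le N^{1-\epsilon}$, making it standard would lose at most $2/100$ in advantage, a contradiction. Hence it communicates $\Omega(N^{1-\epsilon})$ bits.

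Given $n$, choose the largest $d$ with $2KN\le n$, and pad the points with zero coordinates. Then $N^{1-\epsilon}=\Omega(n^{1-3\epsilon})$. Since $\epsilon$ was arbitrary, the theorem follows. ∎

## 4 Proof of Lemma 3.1

### 4.1 Free Sets and Smooth Functions

We first show that the locations of a free set can be treated as independent, at a price that does not depend on $L$.

**Lemma 4.1.** *Let $T$ be free over $U$, with $|T|=L$. For every $\Gamma:\Omega^U\times\Omega^T\to\mathbb R$,*
$$\mathbf E\,|\Gamma(\omega(U),\omega(T))|\le\sqrt N\cdot\max_{x\in\Omega^U}\Big(\mathbf E_{y\sim\Omega^T}\,\Gamma(x,y)^2\Big)^{1/2}.$$

**Proof.** Apply Gram–Schmidt to $T$, starting from the span of $U$. This gives orthonormal vectors $\tilde u\perp U$ with $\angle(u,\tilde u)\le\arcsin\kappa\le\pi\kappa/2$.

Consider one coordinate of the placement. The bits of the vectors $\tilde u$ are uniform, mutually independent, and independent of the bits of $U$. They equal the bits of $T$ except with probability $L\kappa/2=2^{-L-1}$. Let $f$ be the density of the true joint law with respect to this product law. Then $0\le f\le2^L$, and under the product law $\mathbf Ef=1$ and $\mathbf E|f-1|\le2^{-L}$. Hence $\mathbf Ef^2=1+\mathbf E(f-1)^2\le2$.

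The density for all $d$ coordinates thus has second moment at most $2^d=N$. Apply Cauchy–Schwarz. ∎

Given points $x_1,\dots,x_\ell\in\Omega$ and signs $\sigma_1,\dots,\sigma_\ell$, write $D_ih(y)=h(y+\sigma_ie_{x_i})-h(y)$. For $J\subseteq[\ell]$, let $D_J=\prod_{i\in J}D_i$ and $v_J=\sum_{i\in J}\sigma_ie_{x_i}$.

**Definition 4.2.** For $\Lambda\ge1$, a function $h:\mathbb Z^\Omega\to(0,\infty)$ is *$(\Lambda,\theta)$-smooth* if, for every $y$:

1. $h(y\pm e_x)\le\Lambda h(y)$ for all $x\in\Omega$;
2. $\mathbf E\,|D_{[\ell]}h(y)|\le\theta^\ell h(y)$ for all $\ell\le L$ and all signs, where the $x_i$ are independent and uniform.

Translates of a smooth function are smooth with the same parameters.

**Lemma 4.3.** *A product of $q$ functions that are $(\Lambda,\theta)$-smooth is $(\Lambda^q,q\Lambda^q\theta)$-smooth. The reciprocal of a $(\Lambda,\theta)$-smooth function is $(\Lambda,2L\Lambda\theta)$-smooth.*

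**Proof.** Condition 1 is immediate in both cases. For condition 2 we use the Leibniz rule
$$D_{[\ell]}(hg)(y)=\sum_{J\subseteq[\ell]}D_Jh(y)\cdot D_{[\ell]\setminus J}\,g(y+v_J).$$
In each term, average first over the $x_i$ with $i\notin J$. If $h$ has second parameter $\theta'$ and $g$ is $(\Lambda,\theta)$-smooth, this shows that $hg$ has second parameter $\Lambda\theta'+\theta$. Induction on $q$ gives the first claim.

Next let $h$ be $(\Lambda,\theta)$-smooth, $g=1/h$, and $\theta'=2L\Lambda\theta$. For $\ell\ge1$ the left side of the Leibniz rule is zero. Isolating the term $J=\emptyset$ and inducting on $\ell$ gives
$$\mathbf E\,|D_{[\ell]}g(y)|\le\big((\theta'+\Lambda\theta)^\ell-\theta'^\ell\big)\,g(y)\le\theta'^\ell g(y),$$
because $(1+\frac1{2L})^L\le2$. ∎

**Lemma 4.4.** *Let $q$ be a positive even integer with $qL\le N$, let $a:\mathbb Z^\Omega\to[2^{-q},1]$, and let $\xi$ have independent $\mathrm{Geo}(\rho)$ entries. Then $h(y)=\mathbf E\,a(y+\xi)$ is $\big(1/\rho,\ 8\rho^{-1}\sqrt{qL/N}\big)$-smooth.*

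**Proof.** Let $w$ be the mass function of $\xi$. We have $h(y+v)=\mathbf E[a(y+\xi)\,w(\xi-v)/w(\xi)]$. This gives condition 1, and also
$$D_{[\ell]}h(y)=\mathbf E_\xi\big[a(y+\xi)\Psi_x(\xi)\big],\qquad\Psi_x(\xi)=\sum_{J\subseteq[\ell]}(-1)^{\ell-|J|}\frac{w(\xi-v_J)}{w(\xi)}.$$
Here $|\Psi_x|\le(2/\rho)^\ell$. Moreover, $\Psi_x$ is a product with one factor for each distinct point in $x=(x_1,\dots,x_\ell)$. Each factor is a mean-zero function of the corresponding entry of $\xi$.

Fix $y$ and $\ell\ge1$. Let $\beta(x)$ be the sign of $D_{[\ell]}h(y)$, and let $W(\xi)=\mathbf E_x[\beta(x)\Psi_x(\xi)]$. Expand $\mathbf E\,W^q$ as an average over $q\ell$ independent points of $\Omega$. A term vanishes if some point occurs exactly once. Otherwise at least $q\ell/2$ of the points repeat an earlier one, which has probability at most $2^{q\ell}(q\ell/N)^{q\ell/2}$. Hence
$$\|W\|_q\le\big(4\rho^{-1}\sqrt{qL/N}\big)^\ell .$$
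By Hölder's inequality and $2^{-q}\le a\le1$,
$$\mathbf E_x|D_{[\ell]}h(y)|=\mathbf E_\xi[a(y+\xi)W(\xi)]\le h(y)^{1-1/q}\|W\|_q\le2h(y)\|W\|_q .\qquad∎$$

**Lemma 4.5.** *The mass function $\mu$ of $z$ is $(e,O(N^{-\epsilon}))$-smooth.*

**Proof.** A unit shift changes $\mu$ by a factor $e^{\pm N^{-\epsilon}}$. The ratio $D_{[\ell]}\mu(y)/\mu(y)$ has one factor for each distinct point among $x_1,\dots,x_\ell$. Each factor has absolute value at most $2^L(e^{LN^{-\epsilon}}-1)=O(N^{-\epsilon})$. Reveal the $x_i$ in order. Each repeats an earlier point with conditional probability at most $L/N$, so the expected absolute ratio is at most $(O(N^{-\epsilon})+L/N)^\ell$. ∎

### 4.2 Expanding a Protocol by Rounds

Fix a standard protocol. For a transcript $M=(M_1,\dots,M_r)$, define
$$a_j(y)=\prod_{i\le j,\ i\equiv j\ (\mathrm{mod}\ 2)}\Pr[M_i\mid M_{<i},\text{ the speaker holds }y],\qquad h_j(y)=\mathbf E\,a_j(y+\xi).$$
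Set $h_0=h_{-1}=1$ and $\alpha_j=h_j/h_{j-2}$. The function $\alpha_j$ depends on the transcript only through $M_{\le j}$, and $\sum_{M_j}\alpha_j(y)=1$ for every $y$.

We allow a separate shift before each round:
$$\tilde F(b^1,\dots,b^r)=\sum_{M\text{ accepting}}\ \sum_z\mu(z)\prod_{j=1}^r\alpha_j(z+b^1+\dots+b^j).$$
The two players' noises are independent, and each player's product of the $\alpha_j$ telescopes. Hence $F(b)=\tilde F(b,-b,b,\dots)$.

Since $a_j\ge(2^{-s}/100r)^r$, Lemma 4.4 applies with $q=O(N^{1-\epsilon})$. By Lemmas 4.3–4.5, the functions $\mu$, $h_j$ and $1/h_j$ are all $(N^\eta,O(N^{2\eta-\epsilon/2}))$-smooth. Any product of at most $2r$ translates of them therefore has second parameter
$$\theta=O\big(N^{(2r+2)\eta-\epsilon/2}\big)=O(N^{-\epsilon/4}).\tag{1}$$

Fix a placement of $S$. For $u\in S$, let $\tau_{u,j}$ be the operator that shifts the $j$-th argument of $\tilde F$ by $(-1)^{j-1}\sigma_ue_{\omega(u)}$. Then $\hat\Phi(S)$ is the expectation, over the placement, of
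$$\prod_{u\in S}\Big(\prod_{j}\tau_{u,j}-I\Big)\tilde F(b,-b,\dots).$$
Substitute the telescoping identity
$$\prod_j\tau_{u,j}-I=\sum_j(\tau_{u,j}-I)\prod_{i>j}\tau_{u,i}.$$
This gives one term for each of the $r^{|S|}$ ordered partitions $S=S_1\sqcup\dots\sqcup S_r$. In that term, a point of $S_j$ affects only the arguments $j,\dots,r$.

Fix a partition. As $S$ is hidden, some $S_j$ contains an $L$-element set $T$ that is free over $S_{<j}$. Multiply out all differences other than $\tau_{u,j}-I$ for $u\in T$. We obtain at most $2^{|S|}$ expressions
$$\pm\prod_{u\in T}(\tau_{u,j}-I)\,\tilde F(b^1,\dots,b^r),\tag{2}$$
in which $b^1,\dots,b^{j-1}$ depend on the placement only through $\omega(S_{<j})$.

Change variables to $y=z+b^1+\dots+b^j$. Then
$$\tilde F=\sum_{M_{<j}}\sum_y\nu_{M_{<j}}(y-b^j)\,g_{M_{<j}}(y),$$
where
$$\nu_{M_{<j}}(y)=\mu\Big(y-\sum_{k<j}b^k\Big)\prod_{i<j}\alpha_i\Big(y-\sum_{i<k<j}b^k\Big).$$
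The function $g_{M_{<j}}$ sums the remaining factors over accepting continuations. It takes values in $[0,1]$ and does not depend on the argument $b^j$. So the absolute value of (2) is at most
$$\Gamma=\sum_{M_{<j}}\sum_y|D_T\,\nu_{M_{<j}}(y)|,$$
where $D_T$ takes differences, with the appropriate signs, at the points $\omega(u)$ for $u\in T$.

The quantity $\Gamma$ depends only on $\omega(S_{<j})$ and $\omega(T)$. Since $\sum_{M_{<j},y}\nu_{M_{<j}}(y)=1$, we always have $\Gamma\le2^L$. If $\omega(S_{<j})$ is fixed and $\omega(T)$ is replaced by independent uniform points, then (1) gives $\mathbf E\,\Gamma\le\theta^L$, and hence $\mathbf E\,\Gamma^2\le(2\theta)^L$. By Lemma 4.1, under the true placement,
$$\mathbf E\,\Gamma\le\sqrt N\,(2\theta)^{L/2}=O\big(N^{1/2-\epsilon L/8}\big)=O(1/N).$$
Summing the at most $(2r)^{|S|}$ expressions proves Lemma 3.1. ∎

## 5 Proof of Lemma 3.2

We derive Lemma 3.2 from its dual form.

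**Lemma 5.1.** *Let $C\ge1$. There is no function $P$ on types such that*
$$|\mathrm{ch}(G)|\le P(G)\le C\cdot\mathrm{cost}(G)\quad\text{for all }G,\tag{3}$$
*and $\hat P(S)=0$ for all hidden $S$.*

**Proof of Lemma 3.2 assuming Lemma 5.1.** The functions satisfying (3) form a product of nonempty compact intervals, and each equation $\hat P(S)=0$ defines a closed subset. By Tychonoff's theorem, finitely many of these equations already have no common solution. Let $\mathcal F$ consist of the types of all subsets of the corresponding configurations.

Write $\#(S,G)$ for the number of subsets of $G$ of type $S$. Introduce a real variable $x_S$ for each nonempty visible $S\in\mathcal F$. The system
$$|\mathrm{ch}(G)|\le\sum_S\#(S,G)\,x_S\le C\cdot\mathrm{cost}(G)\qquad(G\in\mathcal F)$$
is infeasible. Farkas' lemma gives $y_G,n_G\ge0$ with $\sum_G(y_G-n_G)\#(S,G)=0$ for every such $S$, and
$$\sum_Gn_G|\mathrm{ch}(G)|>C\sum_Gy_G\,\mathrm{cost}(G).$$
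Scale both families by a common factor so that each sums to at most one. Put the remaining probability on the empty configuration. This gives $\mathcal Y$ and $\mathcal N$. ∎

For the rest of the section, suppose that $P$ satisfies the conditions of Lemma 5.1.

### 5.1 Nearly Orthogonal Parts Do Not Interact

Call two sets of vectors *$\zeta$-orthogonal* if $|\langle x,y\rangle|\le\zeta\|x\|\|y\|$ for all $x$ and $y$ in their respective spans.

**Lemma 5.2.** *If $S=S'\sqcup S''$, with both parts nonempty and $\kappa^2$-orthogonal, then $\hat P(S)=0$.*

**Proof.** Let $H',H''$ be the two spans. Let $A'=\kappa I$ on $H'$. Let $A'':H''\to H'$ be $\kappa^{-1}$ times the orthogonal projection. Both maps have norm at most $\kappa$, and $\langle A'x,A''y\rangle=\langle x,y\rangle$.

Form a configuration $S^{a,b}$ from $a$ copies of $S'$ and $b$ copies of $S''$ as follows. Use one shared copy of $H'$, and one private orthogonal summand for each of the $a+b$ copies. A vector $x$ is sent to $Ax$ in the shared summand plus $(I-A^*A)^{1/2}x$ in the private summand of its copy, where $A$ is $A'$ or $A''$ as appropriate.

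Each copy is isometric to its original, and $S^{1,1}$ has the type of $S$. Every vector has projection of norm at most $\kappa$ onto the span of all the other copies, because its private part is orthogonal to that span.

Any subset meeting at least $rL$ copies is hidden. Indeed, in any ordered partition of it, some part meets $L$ copies that no earlier part meets. One point from each of these copies gives the required free set.

By symmetry among the copies, there are therefore constants $c_{ij}$ such that
$$P(S^{a,b})=\sum_{i+j<rL}c_{ij}\binom ai\binom bj\qquad\text{for all }a,b\ge0.$$
By (3), this polynomial lies between $0$ and $C|S|(a+b)$ on $\mathbb Z_{\ge0}^2$. So it has degree at most one and no constant term. This gives $P(S)=P(S')+P(S'')$.

The same argument gives $P(U)=P(U\cap S')+P(U\cap S'')$ for every $U\subseteq S$. Each of the two summands cancels in the alternating sum defining $\hat P(S)$. ∎

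### 5.2 Locality on Hypercubes

Let $\delta=1/(8C)$ and $t=\cos(\pi\delta^p)\in(0,1)$. Choose unit vectors $\psi_0,\psi_1\in\mathbb R^2$ with inner product $t$. For any finite set $E$, embed $\{0,1\}^E$ by
$$\psi(w)=\bigotimes_{e\in E}\psi_{w_e},\qquad\text{so that}\qquad\langle\psi(w),\psi(w')\rangle=t^{\|w-w'\|_1}.$$
We regard signed subsets of $\{0,1\}^E$ as configurations through $\psi$. Their types are determined by signs and Hamming distances, and matching two adjacent points costs $\delta$. In the rest of this section, distances are Hamming distances, and no constant depends on $E$.

**Lemma 5.3.** *For every $R\ge0$ there is $\mathrm{sep}(R)>0$ with the following property. If $X,Y\subseteq\{0,1\}^E$ are each covered by $rL$ balls of radius $R$, and are at distance at least $\mathrm{sep}(R)$, then they are $\kappa^2$-orthogonal.*

**Proof.** First consider two balls of radius $R$, with centers $w$ and $w'$. Let $\Pi_i$ be the projection onto $\psi_i$, let $\lambda=(1-t)/6$, and put
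$$Q_w=\bigotimes_e\big(\Pi_{w_e}+\lambda(I-\Pi_{w_e})\big).$$
The ball about $w$ lies in the span of the eigenvectors of $Q_w$ with eigenvalue at least $\lambda^R$. So every $x$ in its span is $Q_wx'$ for some $x'$ with $\|x'\|\le\lambda^{-R}\|x\|$. Since $\|\Pi_0\Pi_1\|=t$,
$$\|Q_wQ_{w'}\|\le(t+3\lambda)^{\|w-w'\|_1}=\Big(\frac{1+t}2\Big)^{\|w-w'\|_1}.$$
Set $J=2rL$ and $\zeta=\kappa^2/(2J)$. It follows that there is $g(R)>0$ such that the two balls are $\zeta$-orthogonal whenever $\|w-w'\|_1\ge g(R)$.

Now cover $X\cup Y$ by at most $J$ balls of radius $R'=R$. While two centers are closer than $g(R')$, delete one of them and replace the common radius $R'$ by $R'+g(R')$. The balls still cover $X\cup Y$. The process stops within $J$ steps, with pairwise $\zeta$-orthogonal balls whose radius is at most some $R^*$ depending only on $R$. Put $\mathrm{sep}(R)=2R^*+1$, so that no ball meets both $X$ and $Y$.

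Write $x\in\mathrm{span}(X)$ as $\sum_ix_i$, with one term from the span of each ball meeting $X$. Write $y\in\mathrm{span}(Y)$ as $\sum_jy_j$ in the same way. Then $\|x\|^2\ge(1-J\zeta)\sum_i\|x_i\|^2\ge\frac12\sum_i\|x_i\|^2$, and likewise for $y$. Hence
$$|\langle x,y\rangle|\le\zeta\sum_i\|x_i\|\sum_j\|y_j\|\le2J\zeta\,\|x\|\|y\|=\kappa^2\|x\|\|y\|.\qquad∎$$

**Lemma 5.4.** *There is an integer $k\ge1$ such that $\hat P(S)=0$ for every signed $S\subseteq\{0,1\}^E$ of diameter greater than $k$.*

**Proof.** We may assume that $S$ is visible. Let $S_1,\dots,S_r$ be a partition witnessing this. Define $R_0=0$ and $R_j=R_{j-1}+\mathrm{sep}(R_{j-1})$. We show by induction that $S_{\le j}$ is covered by $jL$ balls of radius $R_j$.

Choose a maximal $T\subseteq S_j$ whose points are at distance at least $\mathrm{sep}(R_{j-1})$ from each other and from $S_{<j}$. By Lemma 5.3 and the induction hypothesis, any $L$ points of $T$ would be free over $S_{<j}$. So $|T|<L$. By maximality, every point of $S_j$ is within $\mathrm{sep}(R_{j-1})$ of $T\cup S_{<j}$, which completes the induction.

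Take $k\ge rL\,(2R_r+\mathrm{sep}(R_r))$. If $S$ has diameter greater than $k$, it splits into two nonempty parts at distance at least $\mathrm{sep}(R_r)$. Lemmas 5.3 and 5.2 then give $\hat P(S)=0$. ∎

### 5.3 From Hypercubes to Graphs

A *signed graph* is a finite simple graph with a sign on each vertex, in which adjacent vertices have opposite signs. Its charge is the sum of the signs. Define colors recursively: $\chi_0(v)$ is the sign of $v$, and $\chi_{j+1}(v)$ is the pair consisting of $\chi_j(v)$ and the multiset of $\chi_j$-colors of the neighbors of $v$.

The color $\chi_k(v)$ determines the signed tree of non-backtracking walks of length at most $k$ from $v$. Indeed, by induction on $j$, the depth-$j$ branch entered by a step from $u$ to $u'$ is determined by $\chi_j(u)$ and $\chi_j(u')$. To see this, remove one copy of $\chi_{j-1}(u)$ from the neighbor multiset of $u'$ and recurse.

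**Lemma 5.5.** *There is a function $\phi$ on colors such that, for every signed graph $H$ and every matching $M$ in $H$,*
$$|\mathrm{ch}(H)|\le\sum_{v\in H}\phi(\chi_k(v))\le C\big(\delta|M|+\#\{\text{vertices not covered by }M\}\big).\tag{4}$$

**Proof.** First let $H=(V,E)$ be connected with girth greater than $2k$, and fix $v_0\in V$. For an edge set $w\in\mathbb F_2^E$, let $\partial w\in\mathbb F_2^V$ be its set of odd-degree vertices. The homology cover of $H$ is
$$X=\{w\in\mathbb F_2^E:\ \partial w=v_0+v\text{ for some }v\in V\}.$$
Write $\mathrm{end}(w)=v$, and give $w$ the sign of $v$. Every fiber of $\mathrm{end}$ has the same size $f=|\ker\partial|$.

Suppose $w,w'\in X$ are at distance at most $k$. Then $w+w'$ is a forest with at most two odd-degree vertices. So it is a path, possibly empty, starting at $\mathrm{end}(w)$. Conversely, adding such a path to $w$ gives a point of $X$. By the girth bound, two such paths share only an initial segment.

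The radius-$k$ ball of $X$ about $w$ is therefore isometric, with signs, to the tree determined by $\chi_k(\mathrm{end}(w))$. By Lemma 5.4, the sum of $\hat P(S)/|S|$ over all $S\subseteq X$ containing $w$ is a function $\phi$ of that color alone. Thus
$$P(X)=f\sum_v\phi(\chi_k(v)).$$
Also $\mathrm{ch}(X)=f\cdot\mathrm{ch}(H)$. The matching $M$ lifts to a matching of adjacent points of $X$: pair $w$ with $w+e$ whenever $e\in M$ contains $\mathrm{end}(w)$. Applying (3) to $X$ and dividing by $f$ gives (4). Summing over components removes the connectivity assumption.

For a general $H$, consider the cover with vertex set $V\times\mathbb F_2^E$ and edges $(u,w)\sim(v,w+e)$ for $e=uv$. It preserves colors, and with the lifted matching it multiplies all three quantities in (4) by $2^{|E|}$. A cycle in the cover projects to a closed non-backtracking walk that uses each edge an even number of times. So the girth at least doubles. Iterating reduces to the case already proved. ∎

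### 5.4 Graphs with Identical Local Statistics

The next lemma adapts the degree padding of [KMNT20].

**Lemma 5.6.** *There are signed graphs $Y$ and $Z=Z^+\sqcup Z^-$, each with $\nu>0$ vertices, such that:*

1. *$Y$ and $Z$ have the same multiset of $\chi_k$-colors;*
2. *$Y$ has a matching that covers all but at most $\delta\nu$ vertices;*
3. *$\mathrm{ch}(Z^+)-\mathrm{ch}(Z^-)\ge\nu/2$.*

**Proof.** Initially, let $Y$ consist of $49$ disjoint edges and one $K_{7,7}$. Let $Z^+$ consist of seven stars, each with a negative center and seven positive leaves, and let $Z^-$ be the same with signs reversed. For each sign, both $Y$ and $Z$ have $49$ vertices of degree one and seven of degree seven. So their $\chi_1$-multisets agree. The graph $Y$ has a perfect matching, and $\mathrm{ch}(Z^+)-\mathrm{ch}(Z^-)=84=\frac34\cdot112$.

Given an upper bound $\Delta$ on the degrees and an integer $K$, we *pad* a graph as follows. Take $K$ disjoint copies of it. For each original vertex $v$, add $\Delta-\deg v$ *hubs* of the opposite sign, each adjacent to all $K$ copies of $v$.

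We claim that the new $\chi_{j+1}$-color of a copy of $v$ is a function of the old $\chi_j(v)$, and that this function depends only on $j$, $\Delta$ and $K$. For $j=0$, this holds because every copy has degree $\Delta$. Let $j\ge1$. By induction, the old $\chi_j(v)$ determines the new $\chi_j$-colors of the copy and of its non-hub neighbors. It also determines the number of hubs of $v$. Finally, the neighbors of a hub are $K$ identically colored copies of $v$, so its new $\chi_j$-color is determined by their new $\chi_{j-1}$-color. This proves the claim.

For $j\ge1$, the old $\chi_j(v)$ thus determines the new $\chi_{j+1}$-colors of all copies and hubs of $v$, together with their numbers. So padding $Y$ and $Z$ with the same parameters turns equal $\chi_j$-multisets into equal $\chi_{j+1}$-multisets.

Pad $k-1$ times. The parts $Z^+$ and $Z^-$ remain disconnected from each other. At each step the new hubs form at most a $\Delta/K$ fraction of the vertices. By choosing each $K$ large enough, we ensure that all but a $\delta$ fraction of the final vertices lie in disjoint copies of the initial graphs. This gives item 2. The charge difference is at least $\big(\frac34(1-\delta)-\delta\big)\nu\ge\nu/2$, since $\delta\le1/8$. ∎

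**Proof of Lemma 5.1.** Applying Lemma 5.5 to $Z^+$, $Z^-$ and $Y$ gives
$$\frac\nu2\le|\mathrm{ch}(Z^+)|+|\mathrm{ch}(Z^-)|\le\sum_{v\in Z}\phi(\chi_k(v))=\sum_{v\in Y}\phi(\chi_k(v))\le2C\delta\nu=\frac\nu4 ,$$
a contradiction. ∎

This completes the proof of Theorem 1.

## 6 A Two-Pass Algorithm for EMD

This section is independent of Sections 3–5. Let $V$ be a finite metric space with integer distances, in which balls of radius $t$ have at most $D^t$ points. Let $2\le R\le D$. For $b\in\mathbb R^V$, define
$$\|b\|_R=\max\{\langle f,b\rangle:\ f\text{ is }1\text{-Lipschitz and }|f|\le R\}.$$
Then $\|b\|_1/2\le\|b\|_R\le R\|b\|_1$.

**Lemma 6.1 (Local Formula).** *There are numbers $\phi(v)\in[0,2R|b(v)|]$, each determined by the entries of $b$ within distance $O(R^2\log^3D)$ of $v$, such that*
$$\|b\|_R\le\sum_v\phi(v)\le O(\log^3R)\cdot\|b\|_R .$$

### 6.1 Proof of Theorem 2 assuming Lemma 6.1

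*Reducing the dimension.* We use the random parities of [KOR00]. Let $h=\lfloor\log_2d\rfloor$, and let $M=\Theta(\log n)$ be sufficiently large. Map each point to blocks $x_0,\dots,x_h\in\{0,1\}^M$. Each bit of block $j$ is an independent random parity that includes each coordinate with probability $2^{-j-1}$. Give the image space the metric $\sum_j2^j\|x_j-y_j\|_1$.

Two points at distance $t$ disagree on a bit of block $j$ with probability $\frac12(1-(1-2^{-j})^t)$. This is at most $t2^{-j-1}$, and it exceeds $0.3$ when $t\ge2^j$. So their expected image distance is at most $(h+1)Mt/2$. By a Chernoff bound for block $\lfloor\log_2t\rfloor$, with high probability every pair in $A\cup B$ has image distance at least $Mt/8$. Hence, with probability at least $0.9$, the Earth Mover's Distance $W$ between the images satisfies
$$\tfrac M8\,\mathsf{EMD}_1(A,B)\le W\le10(h+1)M\,\mathsf{EMD}_1(A,B).\tag{5}$$

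*Separating the scales.* Let $V_j$ be the space of blocks $j,\dots,h$, with metric $\sum_{i\ge j}2^{i-j}\|x_i-y_i\|_1$. It satisfies our assumptions with $D=(h+1)M+1$. Let $b^j$ be the image of $A-B$ in $V_j$. We claim that
$$\max_j2^j\|b^j\|_R\le W\le\frac{2M}R\sum_j2^j\|b^j\|_R .\tag{6}$$
The first inequality follows by pulling test functions back to $V_0$.

For the second, let $f$ be $1$-Lipschitz on $V_0$. Let $f_j$ be its uniform average over the blocks before $j$, so that $f_0=f$ and $f_{h+1}$ is constant. The function $f_j-f_{j+1}$ is $2^{j+1}$-Lipschitz on $V_j$ and is bounded by $2^jM$. Since $R\le M$, multiplying it by $R/(2^{j+1}M)$ gives a valid test function for $\|b^j\|_R$. Summing over $j$ proves (6).

*The two passes.* For each $j$, let $\Phi_j$ be the sum in Lemma 6.1 for $b^j$. If $b^j=0$, then $\Phi_j=0$. Otherwise
$$\Phi_j=\|b^j\|_1\cdot\mathbf E_v\big[\phi(v)/|b^j(v)|\big],$$
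where $v$ is drawn with probability proportional to $|b^j(v)|$. The variable in the expectation lies in $[0,2R]$ and has mean at least $1/2$.

We use two standard linear sketches, each of size $D^{O(1)}$ here. One estimates $\|b^j\|_1$ within $1\pm0.1$ [Ind06]. The other draws such a $v$, up to total variation error $1/\mathrm{poly}(n)$ [JW18]. Their failure probabilities can be reduced by repetition.

In the first pass, estimate each norm and draw $O(R\log d)$ samples for each $j$. In the second pass, store $b^j$ on the ball of radius $O(R^2\log^3D)$ about each sample, and evaluate $\phi$ at the sample. By a Chernoff bound, with probability at least $0.9$ we obtain estimates $\tilde\Phi_j$ within a factor of $2$ of every $\Phi_j$.

Output $\frac{32}R\sum_j2^j\tilde\Phi_j$. The approximation guarantee follows from (5), (6) and Lemma 6.1. The space is $D^{O(R^2\log^3D)}$, plus $O(dD)$ bits for the parities. Since $\log D=O(\log\log nd)$, the theorem follows. ∎

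### 6.2 Proof of Lemma 6.1

A *plan* for $b$ is a nonnegative matrix $\pi$ on $V\times V$ whose row sums are at most the positive part of $b$ and whose column sums are at most its negative part. Its length is $\mathrm{len}(\pi)=\sum_{x,y}\pi(x,y)\,\mathrm{dist}(x,y)$. Its residual $b^\pi$ is $b$ minus the row sums plus the column sums.

Apply Kantorovich duality to the metric $\min\{\mathrm{dist},2R\}$, with one extra point at distance $R$ from all others. This gives
$$\|b\|_R=\min_\pi\ \mathrm{len}(\pi)+R\|b^\pi\|_1 .\tag{7}$$
The minimum is attained by a plan supported on pairs at distance at most $2R$.

**Claim 6.2.** *Let $\mathrm{OPT}=\|b\|_R$. There is a plan $\pi$, supported on pairs at distance at most $2R$, with*
$$\mathrm{len}(\pi)\le6\,\mathrm{OPT}\qquad\text{and}\qquad\|b^\pi\|_1\le5\sqrt{\mathrm{OPT}\cdot\|b\|_1/R}.$$
*Each $\pi(x,y)$ is determined by the entries of $b$ within distance $O(R^2\log^2D)$ of $x$.*

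**Proof.** Let $\lambda=2\ln(2D)$ and $U=\lambda R$. Call $x$ a *source* if $b(x)>0$. Call $y$ a *sink* if its demand $w(y)=-b(y)$ is positive.

Given prices $u$ on the sinks, each source $x$ divides its mass among the sinks within distance $2R$ and a null option. It does so in proportion to $e^{-\lambda\,\mathrm{dist}(x,y)-u(y)}$ and $e^{-U}$, respectively. Let $Z_x(u)$ be the sum of these weights, and let $\ell_u(y)$ be the total mass received by $y$. Let $g_u(y)$ be $\ln(\ell_u(y)/w(y))$ clipped to $[-1,1]$.

The map $u\mapsto u+g_u$ is nonexpansive in the supremum norm. Indeed, $\ln Z_x(u)$ is $1$-Lipschitz in $u$, and hence so is
$$u(y)+\ln\ell_u(y)=\ln\sum_xb(x)\,e^{-\lambda\,\mathrm{dist}(x,y)}/Z_x(u),$$
where the sum is over sources in range. Clipping takes a median with $u(y)\pm1$, which preserves this property. If no source is in range, then $g_u(y)=-1$ for all $u$.

Starting from $u=0$, iterate $u\leftarrow\frac U{U+1}(u+g_u)$ for $\lceil(U+1)\ln(U+1)\rceil=O(R\log^2D)$ steps. Each step extends the radius of dependence by at most $4R$. Throughout, $\|u\|_\infty\le U$. By contraction, one further step would move $u$ by at most $1/(U+1)$, so the final prices satisfy $\|Ug_u-u\|_\infty\le1$.

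Let $\pi_0$ be the final allocation, with loads $\ell$ and total null mass $n_0$. Let $\pi^*$ be an optimal plan, with loads $\ell^*$ and unused source mass $n^*$. Each source's distribution $q$ minimizes its expected charge minus its entropy $H(q)$, where a sink $y$ charges $\lambda\,\mathrm{dist}(x,y)+u(y)$ and the null option charges $U$. Since $\sum_{y\ne x}e^{-\lambda\,\mathrm{dist}(x,y)/2}\le1$, Gibbs' inequality gives
$$H(q)\le\frac\lambda2\sum_yq_y\,\mathrm{dist}(x,y)+\ln2 .$$
Compare each $q$ with the distribution used by $\pi^*$, sum with weights $b(x)$, and subtract $\langle u,w\rangle$ from both sides. We obtain
$$\frac\lambda2\mathrm{len}(\pi_0)+Un_0+\langle u,\ell-w\rangle\le\lambda\,\mathrm{len}(\pi^*)+Un^*+\langle u,\ell^*-w\rangle+\|b\|_1\le\lambda\,\mathrm{OPT}+\|b\|_1 .$$

At each sink, $g_u\cdot(\ell-w)\ge(\ell-w)^2/(\ell+w)$. Also $\langle u,\ell-w\rangle\ge U\langle g_u,\ell-w\rangle-\|b\|_1$. Therefore
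$$\frac\lambda2\mathrm{len}(\pi_0)+Un_0+U\sum_y\frac{(\ell(y)-w(y))^2}{\ell(y)+w(y)}\le\lambda\,\mathrm{OPT}+2\|b\|_1\le3\lambda\,\mathrm{OPT}.$$
It follows that $\mathrm{len}(\pi_0)\le6\,\mathrm{OPT}$ and $n_0\le3\,\mathrm{OPT}/R$. By Cauchy–Schwarz, $\|\ell-w\|_1\le\sqrt{3\,\mathrm{OPT}\,\|b\|_1/R}$.

Scale down each overloaded column of $\pi_0$ to its demand. This gives a plan $\pi$ with $\|b^\pi\|_1=n_0+\|\ell-w\|_1$. Since $\mathrm{OPT}/R\le\|b\|_1$, the claim follows. ∎

To prove Lemma 6.1, assume $b\ne0$ and put $b_0=b$. Apply the claim to $b_i$ to get a plan $\pi_i$, and let $b_{i+1}$ be its residual. Then
$$\|b_{i+1}\|_R\le\|b_i\|_R+\mathrm{len}(\pi_i)\le7\|b_i\|_R .$$
The numbers $\zeta_i=R\|b_i\|_1/(7^i\|b\|_R)$ therefore satisfy $\zeta_0\le2R$ and $\zeta_{i+1}\le\sqrt{\zeta_i}$. After $I=\lceil\log_2\log_2(2R)\rceil$ applications, $\zeta_I\le2$.

The sum $\pi=\sum_{i<I}\pi_i$ is a plan for $b$, and
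$$\mathrm{len}(\pi)+R\|b^\pi\|_1\le3\cdot7^I\|b\|_R=O(\log^3R)\,\|b\|_R .$$
Set $\phi(v)=\sum_y\pi(v,y)\,\mathrm{dist}(v,y)+R|b^\pi(v)|$. Each unit of mass at $v$ contributes at most $2R$. The radius of dependence is $O(IR^2\log^2D)=O(R^2\log^3D)$. Finally, $\sum_v\phi(v)\ge\|b\|_R$ by (7). ∎

## References

- [ABIW09] A. Andoni, K. Do Ba, P. Indyk, D. Woodruff. Efficient sketches for earth-mover distance, with applications. FOCS 2009.
- [AGŠ12] G. Arzhantseva, E. Guentner, J. Špakula. Coarse non-amenability and coarse embeddings. GAFA, 2012.
- [AIK08] A. Andoni, P. Indyk, R. Krauthgamer. Earth mover distance over high-dimensional spaces. SODA 2008.
- [AN21] S. Assadi, Vishvajeet N. Graph streaming lower bounds for parameter estimation and property testing via a streaming XOR lemma. STOC 2021.
- [CCJLW23] X. Chen, V. Cohen-Addad, R. Jayaram, A. Levi, E. Waingarten. Streaming Euclidean MST to a constant factor. STOC 2023.
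- [CFJKVY22] A. Czumaj, A. Filtser, S. Jiang, R. Krauthgamer, P. Veselý, M. Yang. Streaming facility location in high dimension via geometric hashing. arXiv:2204.02095.
- [Cha02] M. Charikar. Similarity estimation techniques from rounding algorithms. STOC 2002.
- [CJLW22] X. Chen, R. Jayaram, A. Levi, E. Waingarten. New streaming algorithms for high dimensional EMD and MST. STOC 2022; arXiv:2111.03528.
- [CPSV18] L. Chizat, G. Peyré, B. Schmitzer, F.-X. Vialard. Scaling algorithms for unbalanced optimal transport problems. Math. Comp., 2018.
- [Ind04] P. Indyk. Algorithms for dynamic geometric problems over data streams. STOC 2004.
- [Ind06] P. Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. J. ACM, 2006.
- [JW18] R. Jayaram, D. Woodruff. Perfect $L_p$ sampling in a data stream. FOCS 2018.
- [KKL88] J. Kahn, G. Kalai, N. Linial. The influence of variables on Boolean functions. FOCS 1988.
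- [KMNT20] M. Kapralov, S. Mitrović, A. Norouzi-Fard, J. Tardos. Space efficient approximation to maximum matching size from uniform edge samples. SODA 2020.
- [KMW16] F. Kuhn, T. Moscibroda, R. Wattenhofer. Local computation: lower and upper bounds. J. ACM, 2016.
- [KN06] S. Khot, A. Naor. Nonembeddability theorems via Fourier analysis. Math. Ann., 2006.
- [KOR00] E. Kushilevitz, R. Ostrovsky, Y. Rabani. Efficient search for approximate nearest neighbor in high dimensional spaces. SIAM J. Comput., 2000.
- [Ost12] M. Ostrovskii. Low-distortion embeddings of graphs with large girth. J. Funct. Anal., 2012.
- [PR07] M. Parnas, D. Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. Theoret. Comput. Sci., 2007.
- [PSW26] A. Padaki, K. Singal, E. Waingarten. A near-optimal space lower bound for Euclidean diameter estimation in dynamic streams. arXiv:2609.19089.
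- [She17] J. Sherman. Generalized preconditioning and undirected minimum-cost flow. SODA 2017.
- [VY11] E. Verbin, W. Yu. The streaming complexity of cycle counting, sorting by reversals, and other problems. SODA 2011.
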